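\documentclass{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ws}{w^\sharp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A nonlocal Morawetz multiplier for elliptic--hyperbolic equations:\\ shock-free transonic flows in three dimensions are exceptional}
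\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that a generic smooth body in $\R^n$, $n\ge2$, admits no smooth steady potential flow that is subsonic at infinity and supersonic somewhere on the body, whatever the free-stream velocity.
This extends to three dimensions the nonexistence phenomenon that Morawetz established for plane profiles.
No symmetry or convexity is required, and nothing is assumed about the shape of the sonic set.
The main tool is a Morawetz multiplier composed with an operator of order $-1$ along the streamlines. For this test function the sign-changing coefficient drops out of the energy identity.
\end{abstract}

\paragraph{Keywords.} Transonic flow; mixed-type equations; Morawetz multipliers; shock-free flow; generic nonexistence.

\paragraph{Mathematics Subject Classification (MSC2020).} 35M12, 76H05, 35B45, 35Q35.

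\section{Introduction}\label{s:intro}

\paragraph{Model problem.}
By a \emph{body} we mean a compact set $O\subset\R^n$, $n\ge2$, with $C^\infty$ boundary, that is diffeomorphic to a closed ball. Its boundary is the \emph{wall}. A steady irrotational flow in $\Omega:=\R^n\setminus O$ with free-stream velocity $U\in\R^n$ has a potential $\varphi$ satisfying
\begin{equation}\label{eq:flow}
\dv\big(\rho(|\nabla\varphi|^2)\nabla\varphi\big)=0\ \text{ in }\Omega,\qquad
\partial_\nu\varphi=0\ \text{ on }\partial\Omega,\qquad
\nabla\varphi-U\in L^2(\Omega).
\end{equation}
The density $\rho$ is smooth and positive on $[0,q_{\max}^2)$, with $q_{\max}<\infty$. The Mach number at speed $q$ is given by $M^2:=-2q^2\rho'(q^2)/\rho(q^2)$. We assume that there is a sonic speed $q_*\in(0,q_{\max})$ with $M^2<1$ for $q<q_*$ and $M^2>1$ for $q>q_*$. The polytropic law $\rho=(1-\frac{\gamma-1}2q^2)^{1/(\gamma-1)}$, $\gamma>1$, is an example. The mass flux $\bm(p):=\rho(|p|^2)p$ has Jacobian
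\begin{equation}\label{eq:A}
A(p)=\rho\,\big(I-M^2\,|p|^{-2}\,p\otimes p\big),
\end{equation}
so \eqref{eq:flow} is elliptic where $|\nabla\varphi|<q_*$ and hyperbolic where $|\nabla\varphi|>q_*$.

A \emph{shock-free flow} is a single-valued solution of \eqref{eq:flow} with
\begin{equation}\label{eq:smooth}
|U|<q_*,\qquad \sup_\Omega|\nabla\varphi|<q_{\max},\qquad \nabla\varphi\in W^{k,\infty}(\Omega),\qquad k:=n+12 .
\end{equation}
It is \emph{transonic} if $|\nabla\varphi|>q_*$ at some point of the wall.

\paragraph{Motivations and applications.}
For $|U|$ below a critical value, \eqref{eq:flow} has a smooth subsonic solution \cite{FG,DO}. At higher speeds one expects supersonic pockets to form on the wall. In the plane, the hodograph method produces special profiles on which such a pocket carries no shock, and these have been used in wing design \cite{BGK}. In experiments a pocket usually ends in a shock.

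Frankl, Busemann and Guderley \cite{Frankl,Busemann,Guderley} proposed the explanation that shock-free transonic flows exist only for exceptional shapes. The debate became known as the transonic controversy; see \cite{Bers,Mor82}.

\paragraph{Previous results.}
Morawetz \cite{Mor56,Mor64} confirmed this explanation for symmetric plane profiles. She showed that a continuous transonic flow is destroyed by changes of the profile confined to a small arc of the supersonic zone. Cook \cite{Cook} extended the uniqueness theorem behind this result to non-symmetric flows.

These proofs use the hodograph transformation or the stream function, together with the two families of Mach lines. None of these is available in space. To our knowledge, no theorem of this kind has been proved for three-dimensional bodies.

\paragraph{Features of the present approach.}
We prove that \emph{the bodies admitting a transonic shock-free flow form a meagre set in the $C^\infty$ topology} (Theorem~\ref{thm:main}). The result holds in every dimension $n\ge2$. It excludes all free-stream velocities at once, and it excludes all flows rather than only those near a given one.

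The starting point is the multiplier method of Friedrichs \cite{Friedrichs} and Morawetz, in the form used by Perinati, Imbert-G\'erard, Moiola and Stocker \cite{PIMS} for the Tricomi problem. There the form associated with $Ku_{xx}+u_{yy}$ is made coercive by testing with $bv_x+cv_y$. This works under pointwise inequalities that link $b$ and $c$ to $K=K(y)$.

In streamline coordinates, the linearization of \eqref{eq:flow} reads $(Ku_t)_t+\dv_y(B\nabla_yu)$. Here $t=\varphi$, $B$ is positive definite, and $K(t,y)$ has the sign of $1-M^2$. We know nothing else about $K$, so such inequalities cannot be arranged. We test instead with
\begin{equation}\label{eq:idea}
|D_t|^{-1}\big(\chi(t)\,u_t\big).
\end{equation}
The contribution of $K$ is then skew-symmetric up to a smoothing operator, and what remains has the sign of $-\chi'$. As a result, a smooth solution is controlled, up to compact terms, both from upstream and from downstream. A small ripple in the supersonic part of the wall emits a wave that is incompatible with having both bounds.

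Several ingredients are borrowed. Multipliers obtained by integration appear in \cite{LMP}, and Hilbert transforms in time are used to build test functions in \cite{SZ}. Our identity is a positive commutator argument in the sense of \cite{Hormander}. Perturbing a small supersonic part of the wall is the idea of \cite{Busemann,Guderley,Mor56}. The wave is built by a progressive wave expansion \cite{Lax,Ludwig}. The reduction to finitely many parameters is in the spirit of determining modes \cite{FP}.

\paragraph{Notation.}
$B_R$ is the open ball of radius $R$ centred at the origin. On the wall, $\nu$ is the unit normal pointing into the fluid and $\nabla_\tau$ is the tangential gradient. We write $X\lesssim Y$ for $X\le CY$ and $X\simeq Y$ for a two-sided bound. From Section~\ref{s:slabs} on one flow is fixed. Constants may then depend on this flow and on the cutoff functions, but not on the functions being estimated. Table~\ref{tab} lists the main symbols.

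\paragraph{Structure of the paper.}
Section~\ref{s:setting} sorts the flows into countably many classes and introduces streamline coordinates. The multiplier estimate is proved in Section~\ref{s:mult}. Section~\ref{s:ripple} applies it to the linearized problem for a rippled wall. The nonexistence theorem follows in Section~\ref{s:main}, and Section~\ref{s:concl} lists what remains open.

\section{Shock-free flows and their linearization}\label{s:setting}

\subsection{Assumptions on bodies and flows}\label{s:classes}
Fix a reference body with wall $\Gamma$. Let $r$ be the signed distance to $\Gamma$, positive in the fluid, and let $\pi$ be the nearest-point projection onto $\Gamma$. Both are smooth in a collar $\{|r|<r_*\}$. Functions on $\Gamma$ are extended to the collar by composition with $\pi$. The set
\[
\cG:=\{g\in C^\infty(\Gamma):\ \max|g|<r_*\}
\]
is open in a Fr\'echet space, hence is a Baire space. Each $g\in\cG$ defines a body with wall $\Gamma_g:=\{F_g=0\}$, where $F_g:=r-g$, and with exterior $\Omega_g$. These bodies form a neighbourhood of the reference body.

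We record a shock-free flow as a triple $(g,U,\Phi)$, where $\Phi$ is an extension of $\varphi$ with $\nabla\Phi\in W^{k,\infty}(\R^n)$. Let $x_*\in\Gamma$ and $\ell\in C^\infty(\Gamma)$. Let $m$ be an integer so large that the collar lies in $B_{m-1}$. The \emph{class} $\cF=\cF(m,x_*,\ell)$ consists of the triples that satisfy the following conditions.
\begin{enumerate}[label=\textbf{A\arabic*},ref=A\arabic*]
\item\label{A1} Wall: $\N g_{C^{k+1}(\Gamma)}\le m$ and $\max|g|\le r_*-1/m$.
\item\label{A2} Regularity: $|\Phi(0)|+\N{\nabla\Phi}_{W^{k,\infty}(\R^n)}+\N{\nabla\Phi-U}_{L^2(\R^n)}\le m$.
\item\label{A3} Speed: $|\nabla\varphi|\le q_{\max}-1/m$ in $\Omega_g$, and $|\nabla\varphi|\le q_*-1/m$ for $|x|\ge m-1$.
\item\label{A4} Hyperbolicity: $A(\nabla\varphi)\nabla_\tau\ell\cdot\nabla_\tau\ell\le-1/m$ at the point $x_0\in\Gamma_g$ with $\pi(x_0)=x_*$.
\end{enumerate}
Let $\cB(\cF)\subset\cG$ be the set of those $g$ that occur in $\cF$.

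\begin{lemma}\label{lem:classes}
Each set $\cB(\cF)$ is closed in $\cG$. There are countably many classes whose union contains every transonic shock-free flow with $g\in\cG$.
\end{lemma}
\begin{proof}
Let $(g_j,U_j,\Phi_j)\in\cF$ and $g_j\to g$. Along a subsequence, $U_j$ converges and $\Phi_j$ converges in $C^k_{\rm loc}$. The equations and \ref{A1}--\ref{A4} pass to the limit, which proves the first claim.

For any shock-free flow, $\nabla\varphi-U$ is Lipschitz and square integrable, so it tends to zero at infinity. Hence \ref{A1}--\ref{A3} hold for large $m$. At a supersonic point of the wall, $\nabla_\tau\varphi=\nabla\varphi$ and $A\nabla\varphi\cdot\nabla\varphi=\rho(1-M^2)|\nabla\varphi|^2<0$. So \ref{A4} holds for large $m$ if $x_0$ is close to this point and $\ell$ is $C^1$-close to $\varphi$ on the wall. It suffices to let $x_*$ and $\ell$ run through countable dense subsets of $\Gamma$ and $C^\infty(\Gamma)$.
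\end{proof}

\subsection{Streamline coordinates and norms}\label{s:slabs}
Fix a flow in a class $\cF$. Write $\Omega=\Omega_g$, $A=A(\nabla\varphi)$ and
\[
\cL u:=\dv(A\nabla u),\qquad \cA(u,z):=\int_\Omega A\nabla u\cdot\nabla z .
\]
On the wall $A\nu=\rho\nu$, because $\nabla\varphi$ is tangential. Hence, for $z$ of bounded support,
\begin{equation}\label{eq:green}
\cA(u,z)=-\int_\Omega(\cL u)\,z-\int_{\Gamma_g}\rho\,(\partial_\nu u)\,z .
\end{equation}
Set $D:=\Omega\cap B_{m+2}$ and, for $s\in\{\frac12,1\}$,
\[
\N u_{-s}:=\sup\Big\{\int_Duz:\ \N z_{H^s(D)}\le1\Big\}.
\]
The set $S:=\{x\in\overline\Omega:|\nabla\varphi|\ge q_*\}$ is compact. We fix $\omega\in C^\infty(\overline\Omega)$ equal to $1$ near $S$, with compact support $\cK\subset B_m\cap\{\nabla\varphi\ne0\}$.

Where $\nabla\varphi\neq0$, the field $X:=\nabla\varphi/|\nabla\varphi|^2$ is tangent to the wall and satisfies $X\varphi=1$. The set $\Sigma_t:=\{x\in\overline\Omega:\varphi(x)=t,\ \nabla\varphi(x)\ne0\}$ is a manifold of dimension $n-1$ with boundary on the wall.

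\begin{lemma}\label{lem:noncompact}
No connected component of $\Sigma_t$ is compact.
\end{lemma}
\begin{proof}
A compact component, oriented by $\nabla\varphi$, is a relative cycle of the pair $(\overline\Omega,\partial\Omega)$. By excision, $H_{n-1}(\overline\Omega,\partial\Omega)\cong H_{n-1}(\R^n,O)=0$, since $O$ is contractible. The field $\rho\nabla\varphi$ is divergence free and tangent to the wall. By Stokes' theorem its flux through the component vanishes. But this flux is the integral of $\rho|\nabla\varphi|>0$.
\end{proof}

Given $t_1\in\R$, choose a relatively compact open set $Y\subset\Sigma_{t_1}$ and a compact set $Y'\subset Y$ whose interior contains $\cK\cap\Sigma_{t_1}$. If the open interval $I\ni t_1$ is short enough, the flow of $X$ identifies $I\times Y$ with a relatively open subset of $\overline\Omega$ on which $\varphi=t$, and
\[
\cK\cap\{\varphi\in I\}\subset I\times Y' .
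\]
We call $(I,Y)$ a \emph{slab}; the set $Y$ may be empty. Streamlines are orthogonal to the level sets of $\varphi$. So \eqref{eq:A} gives, for $z$ supported in the slab,
\begin{equation}\label{eq:form}
\cA(u,z)=\int_I\int_Y\big(Ku_tz_t+B\nabla_yu\cdot\nabla_yz\big)\,dy\,dt .
\end{equation}
Here $K$ is a positive multiple of $1-M^2$, and $B$ is symmetric and positive definite. Both are of class $C^{k-2}$. When a calculation involves only a compact subinterval of $I$, we modify them outside that subinterval so that they are constant for large $|t|$ and $B$ stays positive definite.

For $v$ compactly supported in $I\times Y'$ we define
\[
\N v_{(s)}:=\N v_{H^s(\R;H^1(Y))}.
\]
A function on $\Sigma_{t_1}$ with compact support and zero gradient vanishes, by Lemma~\ref{lem:noncompact}. Rellich's theorem therefore gives a Poincar\'e inequality for functions supported in $Y'$, and
\begin{equation}\label{eq:poinc}
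\N v_{(s)}\simeq\N{\nabla_yv}_{H^s(\R;L^2(Y))}.
\end{equation}

For a function $\theta$ of one variable we abbreviate $\theta(\varphi)u$ to $\theta u$. The change of coordinates between two slabs has the form $(t,y)\mapsto(t,\tilde y(y))$. So if $\theta$ is compactly supported in both intervals and $\supp u\subset\cK$, the two values of $\N{\theta u}_{(s)}$ are equivalent.

Fix finitely many slabs $(I_j,Y_j)$ and functions $\theta^j\in C_c^\infty(I_j)$ whose sum is $1$ on $\varphi(\cK)$. For $u$ supported in $\cK$, set
\[
\tn u:=\sum_j\N{\theta^ju}_{(-1/2)}.
\]
Then $\N{\theta u}_{(-1/2)}\lesssim\tn u$ in every slab, for $\theta\in C_c^\infty(I)$. Locally $H^{1/2}$ embeds in $H^{1/2}(\R;L^2(Y))$, so duality gives
\begin{equation}\label{eq:embed}
\N u_{-1/2}\lesssim\tn u .
\end{equation}
Finally, for any open interval $I$, bounded or not, we measure the data of $u$ by
\[
\cD(u;I):=\N{\cL u}_{H^1(\Omega\cap\{\varphi\in I\})}+\N{\partial_\nu u}_{H^1(\Gamma_g\cap\{\varphi\in I\})}.
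\]
If $z$ is supported in a fixed compact subset of a slab $I\times Y'$, then \eqref{eq:green} and the trace inequality on $Y$ give
\begin{equation}\label{eq:data}
|\cA(u,z)|\lesssim\cD(u;I)\,\N z_{(-1)}.
\end{equation}

\section{The multiplier estimate}\label{s:mult}

\begin{proposition}[One-sided estimate]\label{prop:onesided}
Let $I_\infty$ be a half-line $(-\infty,T)$ or $(T,\infty)$, and let $\theta\in C^\infty(\R)$ have its support in $I_\infty$. For every $\eps>0$ there is $C_\eps$ such that
\[
\tn{\theta u}\le\eps\tn u+C_\eps\big(\N u_{-1}+\cD(u;I_\infty)\big)
\]
for all $u\in C^3(\overline\Omega)$ supported in $\cK$.
\end{proposition}

The proof rests on two lemmas, each set in a single slab $(I,Y)$. In both, $u$ is as in the proposition and $\ip\cdot\cdot$ is the inner product of $L^2(\R\times Y)$.

All Fourier multipliers act in $t$ only. We use the standard fact that commuting a multiplier with a coefficient lowers its order by one. Only Sobolev orders between $-4$ and $4$ occur, and for these the $C^{k-2}$ regularity of $K$ and $B$ is sufficient.

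\begin{lemma}[Conservation across a slab]\label{lem:conserve}
Let $\theta_1,\theta_2\in C_c^\infty(I)$ with $\theta_1\not\equiv0$. There is $\zeta\in C_c^\infty(I)$ such that
\[
\N{\theta_2u}_{(-1/2)}\lesssim\N{\theta_1u}_{(-1/2)}+\N{\zeta u}_{(-1)}+\cD(u;I).
\]
\end{lemma}
\begin{proof}
Let $G$ be a Fourier multiplier whose symbol is smooth, even, positive, and equal to $1/|\tau|$ for $|\tau|\ge1$. The operator $H:=\partial_tG$ is real and skew-adjoint. Its symbol $\mathsf h$ equals $i\operatorname{sign}\tau$ for $|\tau|\ge1$.

For $b\in C_c^6(\R)$, the commutator $[H,b]$ has a multiple of $(\mathsf h(\tau)-\mathsf h(\tau'))\hat b(\tau-\tau')$ as its kernel on the Fourier side. This kernel vanishes unless $|\tau|+|\tau'|\lesssim1+|\tau-\tau'|$. By Schur's test, $[H,b]$ maps $H^{-2}(\R)$ to $H^2(\R)$.

Now let $\chi\in C_c^\infty(\R)$, and let $b(t,y)$ be a scalar or symmetric coefficient with compact support in $t$. The symmetric part of $bH\chi$ is $\frac12(b[H,\chi]-\chi[H,b])$. Therefore
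\begin{equation}\label{eq:skew}
|\ip{bp}{H(\chi p)}|\lesssim\N p_{H^{-2}(\R;L^2(Y))}^2 .
\end{equation}

Define $\chi\in C_c^\infty(I)$ by $\chi'=\lambda\theta_1^2-\theta_2^2$, where $\lambda:=\int\theta_2^2/\int\theta_1^2$. Choose $\zeta_1,\zeta\in C_c^\infty(I)$ such that $\zeta_1=1$ near the supports of $\chi,\theta_1,\theta_2$, and $\zeta=1$ near $\supp\zeta_1$. Put $v:=\zeta u$ and $p:=\nabla_yv$. The multiplier is
\[
\cM u:=\zeta_1\,G(\chi v_t).
\]
Since $G(\chi p_t)=H(\chi p)-G(\chi'p)$, formula \eqref{eq:form} gives
\begin{equation}\label{eq:identity}
\begin{split}
\cA(u,\cM u)={}&\ip{\zeta_1Kv_t}{H(\chi v_t)}+\ip{\zeta_1'Kv_t}{G(\chi v_t)}\\
&+\ip{\zeta_1Bp}{H(\chi p)}-\ip{\zeta_1Bp}{G(\chi'p)} .
\end{split}
\end{equation}
The first and third terms are $O(\N v_{(-1)}^2)$ by \eqref{eq:skew}. So is the second, because $\zeta_1'$ and $\chi$ have disjoint supports and the kernel of $G$ is smooth off the diagonal. In particular, $K$ contributes only to the remainder.

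For the last term, note that $[G,\theta_j]$ has order $-2$ and $[G^{1/2},B]$ has order $-\frac32$. Hence
\[
\ip{\zeta_1Bp}{G(\theta_j^2p)}=Q_j+O(\N v_{(-1)}^2),\qquad Q_j:=\ip{BG^{1/2}(\theta_jp)}{G^{1/2}(\theta_jp)} .
\]
By \eqref{eq:poinc}, $Q_j\simeq\N{\theta_ju}_{(-1/2)}^2$. Thus \eqref{eq:identity} becomes
\[
Q_2=\lambda Q_1+\cA(u,\cM u)+O(\N v_{(-1)}^2).
\]
The map $v\mapsto\cM u$ has order zero, so $|\cA(u,\cM u)|\lesssim\cD(u;I)\N v_{(-1)}$ by \eqref{eq:data}. The claim follows.
\end{proof}

\begin{lemma}[Compactness of the remainder]\label{lem:remainder}
For $\zeta\in C_c^\infty(I)$ and $\eps>0$,
\[
\N{\zeta u}_{(-1)}\le\eps\tn u+C_\eps\big(\N u_{-1}+\cD(u;I)\big).
\]
\end{lemma}
\begin{proof}
Put $v:=\zeta u$, and let $\tilde\zeta\in C_c^\infty(I)$ equal $1$ near $\supp\zeta$. Let $\Lambda:=(\kappa^2-\partial_t^2)^{1/2}$ with $\kappa\ge1$. The operator $[\Lambda^{-2},B]\Lambda^2$ has norm $O(1/\kappa)$ on $L^2$. We can therefore fix $\kappa$ so large that
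\[
\ip{B\nabla_yv}{\Lambda^{-4}\nabla_yv}\gtrsim\N v_{(-2)}^2 .
\]
Take $z=\zeta\Lambda^{-4}v$ in \eqref{eq:form}. The term containing $B$ is the one just displayed. The term containing $K$ is $O(\N{\tilde\zeta u}^2_{H^{-1}(\R;L^2(Y))})$. With \eqref{eq:data} this gives
\begin{equation}\label{eq:minus2}
\N v_{(-2)}\lesssim\N{\tilde\zeta u}_{H^{-1}(\R;L^2(Y))}+\cD(u;I).
\end{equation}

For distributions with a fixed compact support, $H^{-1/2}(\R;H^1(Y))$ embeds compactly in $H^{-1}(\R;L^2(Y))$. The latter space embeds continuously and injectively in the dual of $H^1(D)$. By Ehrling's lemma, for every $\eps'>0$,
\[
\N{\tilde\zeta u}_{H^{-1}(\R;L^2(Y))}\le\eps'\tn u+C_{\eps'}\N u_{-1}.
\]
We combine this with \eqref{eq:minus2} and with $\N v_{(-1)}\le\eps''\N v_{(-1/2)}+C_{\eps''}\N v_{(-2)}$, choosing first $\eps''$ and then $\eps'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:onesided}]
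By a partition of unity we may assume that $\theta\in C_c^\infty(I)$ for a slab with $I\subset I_\infty$. Since $I_\infty$ is unbounded and $\varphi(\cK)$ is compact, there is a finite chain of slabs with intervals $I^0,\dots,I^l=I$ in $I_\infty$ such that consecutive intervals overlap and $I^0\cap\varphi(\cK)=\emptyset$.

Choose nonzero $\theta_j\in C_c^\infty(I^{j-1}\cap I^j)$ for $1\le j\le l$, and put $\theta_{l+1}:=\theta$. Then $\theta_1u=0$. Apply Lemma~\ref{lem:conserve} to $\theta_j$ and $\theta_{j+1}$ in the $j$th slab, for $j=1,\dots,l$. Lemma~\ref{lem:remainder} bounds the $l$ remainders.
\end{proof}

\begin{remark}[No condition on the type]
Neither the sign of $K$ nor the structure of its zero set was used. The sonic set may be degenerate, tangent to the wall, or disconnected. The price for dropping the sign conditions of \cite{PIMS} is a weak norm and a compact remainder.
\end{remark}

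\section{The linearized problem for a rippled wall}\label{s:ripple}

\subsection{Ripples and the waves they emit}\label{s:waves}
By \ref{A1}, \ref{A2} and \ref{A4}, there is a radius $r_1$, depending only on the class, such that the following construction works in $\overline\Omega\cap B(x_0,r_1)$ for every flow of the class.

In this set the flow is supersonic, and $A\nabla_\tau\ell\cdot\nabla_\tau\ell<0$ on the wall. In particular $\nabla\varphi\cdot\nabla\ell\ne0$ on the wall. The method of characteristics gives two solutions of
\[
A\nabla\psi\cdot\nabla\psi=0,\qquad\psi=\ell\ \text{ on the wall},
\]
with $\partial_\nu\psi=\pm(-A\nabla_\tau\ell\cdot\nabla_\tau\ell/\rho)^{1/2}\neq0$. The matrix $A$ is negative in the direction of $\nabla\varphi$ and positive on its orthogonal complement. Hence, in any slab,
\begin{equation}\label{eq:psi}
\psi_t\ne0,\qquad\nabla_y\psi\ne0 .
\end{equation}
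It follows that $A\nabla\psi\cdot\nabla\varphi=\rho(1-M^2)\nabla\varphi\cdot\nabla\psi\neq0$. The field
\[
Z:=\frac{A\nabla\psi}{A\nabla\psi\cdot\nabla\varphi}
\]
satisfies $Z\varphi=1$ and $Z\psi=0$. We call its integral curves \emph{rays}. Changing the sign of $\partial_\nu\psi$ changes the sign of $Z\cdot\nu$ on the wall. We choose the sign for which $Z\cdot\nabla F_g>0$, so that the rays leave the wall as $\varphi$ increases. Both $|Z|$ and $1/(Z\cdot\nabla F_g)$ are bounded in terms of the class.

Put $t_0:=\varphi(x_0)$. We can now fix $d>0$ and a neighbourhood $V_*$ of $x_*$ in $\Gamma$, both \emph{depending only on the class}, with two properties. First, $|\varphi-t_0|<d$ on the part of the wall above $V_*$. Second, the rays that start there stay in $B(x_0,r_1)$ until $\varphi=t_0+6d$.

Fix $\alpha\in C_c^\infty(V_*)$ equal to $1$ near $x_*$. Since $d\ell(x_*)\ne0$, there is a curve in $\{\alpha=1\}$ that $\ell$ maps diffeomorphically onto a neighbourhood of a compact interval $J$ of positive length. Let
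\[
E:=\{\sigma\in C^\infty(\R):\ \supp\sigma\subset J\},
\]
a Fr\'echet space that again depends only on the class. A \emph{ripple} is a perturbation of $g$ of the form $\alpha\,\sigma(\ell)$ with $\sigma\in E$.

We shall see in Lemma~\ref{lem:quadratic} that, to first order, a ripple produces the Neumann datum $h_0\sigma'(\ell)+h_1\sigma(\ell)$ on $\Gamma_g$, where
\begin{equation}\label{eq:h01}
h_0:=\frac{\alpha\,\nabla\varphi\cdot\nabla\ell}{|\nabla F_g|},\qquad
h_1:=\frac{\nabla\varphi\cdot\nabla\alpha-\alpha\,\partial_r(\nabla\Phi\cdot\nabla F_g)}{|\nabla F_g|}
\end{equation}
and $\partial_r:=\nabla r\cdot\nabla$. Both coefficients are supported in $P:=\Gamma_g\cap\pi^{-1}(\supp\alpha)$, and $h_0\ne0$ where $\alpha\neq0$. Fix a nonzero $\theta_0\in C_c^\infty((t_0+2d,t_0+3d))$.

\begin{lemma}[Emitted wave]\label{lem:wave}
For each $\sigma\in E$ there is $\ws\in C^3(\overline\Omega)$, supported in $S$, such that
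\begin{gather}
\N\ws_{L^2(\Omega)}+\N{\cL\ws}_{H^1(\Omega\cap\{\varphi<t_0+4d\})}+\N{\partial_\nu\ws-h_0\sigma'(\ell)-h_1\sigma(\ell)}_{H^1(\Gamma_g)}\lesssim\N\sigma_{L^2},\label{eq:w1}\\
\tn\ws\lesssim\N\sigma_{H^{1/2}}\lesssim\tn{\theta_0\ws}+\N\sigma_{L^2}.\label{eq:w2}
\end{gather}
\end{lemma}
\begin{proof}
Let $\mathcal Tb:=2A\nabla\psi\cdot\nabla b+b\,\cL\psi$. By the eikonal equation,
\[
\cL\big(b\,F(\psi)\big)=F'(\psi)\,\mathcal Tb+F(\psi)\,\cL b
\]
for any function $F$ of one variable. We solve along the rays
\[
\mathcal Tb_0=0,\qquad\mathcal Tb_1=-\cL b_0,
\]
with initial values on the wall given by $b_0\partial_\nu\psi=h_0$ and $b_1\partial_\nu\psi=h_1-\partial_\nu b_0$. The amplitudes are of class $C^{k-6}$ and are supported on the rays that start in $P$. Moreover, $b_0$ never vanishes on a ray that starts in $\{\alpha=1\}$.

Let $\tilde\sigma(s):=\int_{-\infty}^s\sigma$. Let $\vartheta\in C^\infty(\R)$ equal $1$ for $t\le t_0+4d$ and $0$ for $t\ge t_0+5d$. Define
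\[
\ws:=\vartheta(\varphi)\big(b_0\,\sigma(\psi)+b_1\,\tilde\sigma(\psi)\big),
\]
extended by zero. Then $\cL\ws=\tilde\sigma(\psi)\,\cL b_1$ for $\varphi<t_0+4d$. On the wall,
\[
\partial_\nu\ws=h_0\sigma'(\ell)+h_1\sigma(\ell)+\tilde\sigma(\ell)\,\partial_\nu b_1 .
\]
The gradients $\nabla\psi$ and $\nabla_\tau\ell$ do not vanish on the supports, so \eqref{eq:w1} follows.

In a slab we have
\[
\nabla_y\ws=\vartheta\,b_0\,(\nabla_y\psi)\,\sigma'(\psi)+R,\qquad\N R_{L^2}\lesssim\N\sigma_{L^2}.
\]
By \eqref{eq:psi}, the map $t\mapsto\psi(t,y)$ is locally a diffeomorphism for each $y$. The space $H^{-1/2}$ is locally invariant under such maps and under multiplication by the coefficients. This gives the first inequality in \eqref{eq:w2}.

For the second, let $s\in J$ and take a ray that starts at a point where $\alpha=1$ and $\ell=s$. It contains a point where $\theta_0(\varphi)\ne0$. At that point $\psi=s$, $\vartheta=1$ and $b_0\nabla_y\psi\ne0$. We localize near this point, divide by a nonvanishing component of $\theta_0b_0\nabla_y\psi$, and change variable from $t$ to $\psi$. The result is
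\[
\N{\chi_s\sigma'}_{H^{-1/2}}\lesssim\tn{\theta_0\ws}+\N\sigma_{L^2}
\]
for some $\chi_s\in C_c^\infty(\R)$ equal to $1$ near $s$. Finitely many of these neighbourhoods cover $J$, and $\N\sigma_{H^{1/2}}\lesssim\N{\sigma'}_{H^{-1/2}}+\N\sigma_{L^2}$.
\end{proof}

\subsection{Overdetermination}
The next estimate bounds the ripple itself, and not only the solution, by compact terms.

\begin{proposition}[Estimate of solution and ripple]\label{prop:linear}
Let $w\in C^3(\overline D)$ and $\sigma\in E$. Set
\begin{equation}\label{eq:fh}
f:=\cL w,\qquad h:=\partial_\nu w-h_0\sigma'(\ell)-h_1\sigma(\ell),
\end{equation}
and $\cR:=\N w_{-1}+\N\sigma_{L^2}+\N f_{H^1(D)}+\N h_{H^1(\Gamma_g)}$. Then
\begin{gather}
\N w_{L^2(B_{m+1}\setminus B_m)}\lesssim\cR,\label{eq:shell}\\
\N w_{-1/2}+\N\sigma_{H^{1/2}}\lesssim\cR+\N w_{L^2(B_{m+2}\setminus B_{m+1})}.\label{eq:linear}
\end{gather}
\end{proposition}
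\begin{proof}
We begin with the subsonic region. The compact set $V:=\supp(1-\omega)\cap\overline{B_{m+1}}$ does not meet $S$. Take a cutoff $\chi$ equal to $1$ near $V$ and supported in $(\overline\Omega\cap B_{m+2})\setminus S$. On its support $\cL$ is elliptic and $h_0=h_1=0$.

Testing \eqref{eq:green} with $\chi^4w$ gives $\N{\chi^2w}_{H^1}\lesssim\N{\chi w}_{L^2}+\cR$. We also have $\N{\chi w}_{L^2}^2\le\N w_{-1}\N{\chi^2w}_{H^1}$. Together these give $\N{\chi^2w}_{H^1}\lesssim\cR$. Local regularity for the conormal problem then shows that
\begin{equation}\label{eq:elliptic}
\text{the $H^2$ norm of $w$ in a neighbourhood of $V$ is }\lesssim\cR .
\end{equation}
This includes \eqref{eq:shell}.

Next put $u:=\omega w$ and $\mathcal N:=\tn u+\N\sigma_{H^{1/2}}$. The terms of $\cL u$ and $\partial_\nu u$ that contain derivatives of $\omega$ are controlled by \eqref{eq:elliptic}. The ripple is supported where $\varphi<t_0+d$, and $\omega=1$ there on $P$. With \eqref{eq:w1} we obtain
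\[
\cD\big(u;(t_0+d,\infty)\big)+\cD\big(u-\ws;(-\infty,t_0+4d)\big)\lesssim\cR .
\]
Moreover $\N u_{-1}+\N\ws_{-1}\lesssim\cR$, and $\tn{u-\ws}\lesssim\mathcal N$ by \eqref{eq:w2}. We apply Proposition~\ref{prop:onesided} to $u$ from downstream and to $u-\ws$ from upstream. For every $\eps>0$,
\begin{equation}\label{eq:two}
\tn{\theta_+u}+\tn{\theta_-(u-\ws)}\le\eps\mathcal N+C_\eps\cR
\end{equation}
whenever $\supp\theta_+\subset(t_0+d,\infty)$ and $\supp\theta_-\subset(-\infty,t_0+4d)$.

The two half-lines overlap, so we may take $\theta_+=\theta_-=\theta_0$. Then \eqref{eq:two} bounds $\tn{\theta_0\ws}$, and \eqref{eq:w2} gives $\N\sigma_{H^{1/2}}\lesssim\eps\mathcal N+C_\eps\cR$.

Now take $\theta_++\theta_-=1$ and write
\[
u=\theta_+u+\theta_-(u-\ws)+\theta_-\ws .
\]
By \eqref{eq:two}, \eqref{eq:w2} and the bound on $\sigma$, we get $\tn u\lesssim\eps\mathcal N+C_\eps\cR$. The implied constants do not depend on $\eps$, so a small $\eps$ yields $\mathcal N\lesssim\cR$.

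Finally, \eqref{eq:linear} follows from $w=u+(1-\omega)w$, \eqref{eq:embed} and \eqref{eq:elliptic}.
\end{proof}

\section{Nonexistence of shock-free flows}\label{s:main}

\begin{theorem}[Generic nonexistence]\label{thm:main}
Let $n\ge2$ and fix any reference body in $\R^n$. Consider the set of $g\in\cG$ for which the body with wall $\Gamma_g$ admits a transonic shock-free flow, for at least one free-stream velocity $U$ with $|U|<q_*$. This set is a countable union of closed nowhere dense subsets of $\cG$.

In particular, every body has arbitrarily small $C^\infty$ perturbations that admit no transonic shock-free flow at any subsonic free-stream velocity.
\end{theorem}

The theorem follows from a statement about ripples: those that are compatible with a shock-free flow come in countably many finite-dimensional families.

\begin{proposition}[Admissible ripples]\label{prop:ripples}
Let $\cF$ be a class, let $\alpha$ and $E$ be as in Section~\ref{s:waves}, and let $g_*\in\cG$. The set
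\[
\cS:=\{\sigma\in E:\ g_*+\alpha\,\sigma(\ell)\in\cB(\cF)\}
\]
is contained in a countable union of compact subsets of $L^2(\R)$, each of finite Hausdorff dimension.
\end{proposition}

We prepare the proof by comparing two flows. Let $\sigma_0,\sigma_1\in\cS$, and let $(g_i,U_i,\Phi_i)\in\cF$ with $g_i=g_*+\alpha\sigma_i(\ell)$. We apply Sections~\ref{s:slabs}--\ref{s:ripple} to the flow with index $0$. \emph{Constants may depend on that flow, on the class and on $g_*$, but not on the flow with index $1$.} Set
\[
w:=\Phi_1-\Phi_0,\qquad\sigma:=\sigma_1-\sigma_0,\qquad e:=\N w_{-1}+\N\sigma_{L^2},
\]
and define $f$ and $h$ by \eqref{eq:fh}. By \ref{A1}, \ref{A2} and the choice of $J$,
\begin{equation}\label{eq:bounded}
\N w_{C^k(\overline{B_{m+2}})}+\N\sigma_{C^k(\R)}\lesssim1 .
\end{equation}

\begin{lemma}[Nonlinear terms]\label{lem:quadratic}
$\N f_{H^1(D)}+\N h_{H^1(\Gamma_{g_0})}\lesssim e$.
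\end{lemma}
\begin{proof}
Put $\eta:=\N w_{C^2(\overline D)}+\N\sigma_{C^1}$ and $\delta:=g_1-g_0=\alpha\sigma(\ell)$. We first show that
\begin{equation}\label{eq:sup}
\sup_D|f|+\sup_{\Gamma_{g_0}}|h|\lesssim\eta^2 .
\end{equation}

Modify $\bm(p)$ for $|p|>q_{\max}-1/m$ so that it is smooth on $\R^n$. The function $N_i:=\dv\bm(\nabla\Phi_i)$ is bounded in $C^{k-2}$ and vanishes on $\Omega_{g_i}$. Each point of $\Omega_{g_0}\setminus\Omega_{g_1}$ lies within $\max|\delta|$ of $\Gamma_{g_1}$. Taylor's formula thus gives $|N_1|\lesssim\eta^2$ on $D$. Since $N_1-N_0=\cL w+O(\eta^2)$ on $D$, the bound on $f$ follows.

For $x\in\Gamma_{g_0}$, the point $x':=x+\delta(x)\nabla r(x)$ lies on $\Gamma_{g_1}$. The boundary condition of the second flow reads
\[
0=\big[(\nabla\Phi_0+\nabla w)\cdot(\nabla F_{g_0}-\nabla\delta)\big](x').
\]
We expand about $x$, using \eqref{eq:bounded} for the second-order remainders. The product $\nabla\Phi_0\cdot\nabla F_{g_0}$ vanishes at $x$, so
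\[
0=\delta\,\partial_r(\nabla\Phi_0\cdot\nabla F_{g_0})+\nabla w\cdot\nabla F_{g_0}-\nabla\Phi_0\cdot\nabla\delta+O(\eta^2)\qquad\text{at }x .
\]
Dividing by $|\nabla F_{g_0}|$ and comparing with \eqref{eq:h01} gives the bound on $h$ in \eqref{eq:sup}.

Both $f$ and $h$ are bounded in $C^{k-2}$. By interpolation, their $C^1$ norms are $\lesssim\eta^{2(k-3)/(k-2)}$. It remains to estimate $\eta$. By \eqref{eq:bounded},
\[
\N w_{L^2(D)}^2\le\N w_{-1}\N w_{H^1(D)}\lesssim e\,\N w_{L^2(D)}^{1-1/k},
\]
so $\N w_{L^2(D)}\lesssim e^{k/(k+1)}$. The Gagliardo--Nirenberg inequality and \eqref{eq:bounded} give
\[
\N w_{C^2(\overline D)}\lesssim\N w_{L^2(D)}^{(k-2)/(k+n/2)},\qquad\N\sigma_{C^1}\lesssim\N\sigma_{L^2}^{(k-1)/(k+1/2)} .
\]
Hence the $C^1$ norms of $f$ and $h$ are $\lesssim e^\beta$, where
\[
\beta=\frac{2k(k-3)}{(k+1)(k+n/2)} .
\]
For $k=n+12$ we have $\beta\ge1$. Since $e\lesssim1$, the lemma follows.
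\end{proof}

\begin{lemma}[Far field]\label{lem:far}
$\N w_{L^2(B_{m+2}\setminus B_{m+1})}\lesssim\N w_{L^2(B_{m+1}\setminus B_m)}+|U_1-U_0|$.
\end{lemma}
\begin{proof}
Put $W:=w-(U_1-U_0)\cdot x$, so that $\nabla W\in L^2$. For $|x|\ge m-1$ consider
\[
\mathbf j:=\bm(\nabla\Phi_1)-\bm(\nabla\Phi_0)-\bm(U_1)+\bm(U_0)=\bar A\nabla W+(\bar A-\bar A_\infty)(U_1-U_0).
\]
Here $\bar A$ is the mean of $A(p)$ over the segment from $\nabla\Phi_0$ to $\nabla\Phi_1$, and $\bar A_\infty$ is its mean over the segment from $U_0$ to $U_1$. By \ref{A3} and the convexity of balls, $\bar A$ is uniformly positive definite. By \ref{A2}, $\N{\bar A-\bar A_\infty}_{L^2}\lesssim1$.

The field $\mathbf j$ is square integrable and divergence free. Its flux through each sphere $|x|=R\ge m$ vanishes, because no mass crosses either wall. Let $\xi$ be a cutoff equal to $0$ on $B_m$ and to $1$ outside $B_{m+1/2}$. We claim that
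\[
\int\mathbf j\cdot\nabla(\xi^2W)=0 .
\]
To see this, multiply $\xi^2W$ by a radial cutoff $\chi_R$ that passes from $1$ to $0$ on $B_{2R}\setminus B_R$. The extra term is $\int W\,\mathbf j\cdot\nabla\chi_R$. Since the fluxes vanish, we may subtract from $W$ its mean over $B_{2R}\setminus B_R$. By Poincar\'e's inequality the extra term is then bounded by a constant times the product of the $L^2$ norms of $\mathbf j$ and $\nabla W$ on this shell, and this product tends to zero.

The claim and the positivity of $\bar A$ give
\[
\N{\xi\nabla W}_{L^2}\lesssim\N W_{L^2(B_{m+1}\setminus B_m)}+|U_1-U_0| .
\]
Poincar\'e's inequality on $B_{m+2}\setminus B_{m+1/2}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ripples}]
Proposition~\ref{prop:linear} and Lemmas~\ref{lem:quadratic} and~\ref{lem:far} give
\begin{equation}\label{eq:pair}
\N w_{-1/2}+\N\sigma_{H^{1/2}}\lesssim\N w_{-1}+\N\sigma_{L^2}+|U_1-U_0| .
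\end{equation}
We now replace the right-hand side by finitely many coordinates that do not depend on the flows.

Let $z_1,z_2,\dots\in C_c^\infty(\R^n)$ be the translates and dilates of a fixed mollifier, with rational centres and radii. Those supported in $D$ span a dense subspace of $H^1_0(D)$. They therefore span a dense subspace of $H^{1/2}(D)$, in which $C_c^\infty(D)$ is dense \cite[Ch.~1, Thm.~11.1]{LM}. The unit ball of $H^1(D)$ is precompact in $H^{1/2}(D)$, so for each $\eps>0$ it has a finite $\eps$-net in this span. Consequently, for some $N$,
\[
\N w_{-1}\le\eps\N w_{-1/2}+C_\eps\sum_{j\le N}\Big|\int_{\R^n}wz_j\Big| .
\]
Likewise, let $s_1,s_2,\dots$ be an orthonormal basis of $L^2(J)$. The embedding of $H^{1/2}$ in $L^2(J)$ is compact, so for large $N$
\[
\N\sigma_{L^2}\le\eps\N\sigma_{H^{1/2}}+\sum_{j\le N}\Big|\int_J\sigma s_j\Big| .
\]
For small $\eps$, the first terms on the right are absorbed in \eqref{eq:pair}.

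For each $\varsigma\in\cS$ choose one flow $(g_*+\alpha\varsigma(\ell),U,\Phi)\in\cF$, and set
\[
\mu_N(\varsigma):=\Big(U,\ \Big(\int_{\R^n}\Phi z_j\Big)_{j\le N},\ \Big(\int_J\varsigma s_j\Big)_{j\le N}\Big)\in\R^{n+2N}.
\]
We have shown that for every $\sigma_0\in\cS$ there is an integer $N$ such that
\begin{equation}\label{eq:lip}
\N{\sigma_1-\sigma_0}_{L^2}\le N\,|\mu_N(\sigma_1)-\mu_N(\sigma_0)|\qquad\text{for all }\sigma_1\in\cS .
\end{equation}
Let $\cS_N$ be the set of $\sigma_0\in\cS$ for which \eqref{eq:lip} holds with a given $N$. Then $\cS=\bigcup_N\cS_N$.

On $\cS_N$ the map $\mu_N$ is injective with a Lipschitz inverse. Its range is bounded, by \ref{A1}--\ref{A3}. Thus the closure of $\cS_N$ in $L^2(\R)$ is a Lipschitz image of a compact subset of $\R^{n+2N}$. It is compact and has Hausdorff dimension at most $n+2N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
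Every flow of a class is transonic, by \ref{A4}. By Lemma~\ref{lem:classes}, the set in the theorem is therefore a countable union of closed sets $\cB(\cF)$. We show that each of them has empty interior.

Suppose that $g_*$ is an interior point of $\cB(\cF)$. The map $\sigma\mapsto\alpha\sigma(\ell)$ is continuous from $E$ to $C^\infty(\Gamma)$, so $\cS$ contains a neighbourhood of $0$ in $E$. Each compact set in Proposition~\ref{prop:ripples} meets $E$ in a closed subset of $E$. By Baire's theorem, one of them contains a nonempty open subset of $E$.

Such an open set contains balls in affine subspaces of every finite dimension. Its Hausdorff dimension in $L^2(\R)$ is infinite, which is a contradiction.

The last statement follows because $\cG$ is a Baire space and the reference body was arbitrary.
\end{proof}

\begin{remark}[Comparison with the plane theory]
For $n=2$, Theorem~\ref{thm:main} does not contain the results of \cite{Mor56,Mor64}, which need much less regularity of the flow than \eqref{eq:smooth}. On the other hand, it needs no symmetry and no information on the supersonic zone, and it treats all free-stream velocities simultaneously. It is consistent with the shock-free profiles of \cite{BGK}, since it says only that such shapes are exceptional.
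\end{remark}

\section{Conclusions}\label{s:concl}
Composing a Morawetz multiplier with $|D_t|^{-1}$ along the streamlines gives an a priori estimate for the linearized potential equation with no condition on the change of type. The estimate holds from upstream and from downstream, so the problem is overdetermined wherever the flow is supersonic on the wall. It follows that a generic smooth body, in three dimensions or in any dimension $n\ge2$, admits no transonic shock-free flow.

Several questions are left open. The exponent $k=n+12$ is not optimized, and we do not exclude flows with a continuous but less regular velocity. We have not treated flows whose supersonic zone avoids the wall, bodies with edges or handles, or plane flows with circulation. The theorem also says nothing about the existence of solutions with shocks.

\begin{table}[ht]
\centering
\begin{tabular}{|c|l|c|}
\hline
\textbf{Symbol}&\textbf{Meaning}&\textbf{Definition}\\\hline
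$\bm$, $A$, $M$, $q_*$&mass flux, its Jacobian, Mach number, sonic speed&\S\ref{s:intro}\\
$\cG$, $\Gamma_g$, $F_g$&space of walls, wall, its defining function&\S\ref{s:classes}\\
$\cF$, $\cB(\cF)$&class of flows, walls occurring in it&\S\ref{s:classes}\\
$\cL$, $\cA$, $\cD$&linearized operator, its form, size of the data&\S\ref{s:slabs}\\
$S$, $\omega$, $\cK$&non-subsonic set, cutoff, support of the cutoff&\S\ref{s:slabs}\\
$\N\cdot_{-s}$, $\N\cdot_{(s)}$, $\tn\cdot$&dual norm, slab norm, global streamline norm&\S\ref{s:slabs}\\
$\cM$&nonlocal multiplier&Lemma~\ref{lem:conserve}\\
$\alpha\sigma(\ell)$, $E$, $\ws$&ripple, space of profiles, emitted wave&\S\ref{s:waves}\\\hline
\end{tabular}
\caption{Main symbols.}\label{tab}
\end{table}

\end{document}
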